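\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\N}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Drag, vortex shedding and the Kutta condition for the Navier--Stokes
equations past a sharp edge in the inviscid limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
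\noindent We consider Leray solutions $u_\nu$ of the unforced Navier--Stokes
equations with the no-slip condition outside a fixed obstacle with a sharp edge,
such as a thin plate, a disc or a cusped profile, in two or three dimensions. If
the datum $u_0$ turns around the edge, we prove that
$\norm{u_\nu(t)-u_0}_{L^2}^2$ is comparable to $t^{2/3}+\sqrt{\nu t}\,|\log t|$
for small $t$, uniformly in the viscosity $\nu\le1$. Hence the inviscid limit
fails for an impulsively started plate or disc: the drag does not vanish as
$\nu\to0$, and every weak limit carries vorticity inside the fluid. We also show
that strong inviscid limits obey the Kutta condition, and that in the plane the
inviscid limit fails for generic smooth, compactly supported data. The proof
uses locally truncated correctors similar to those that H\"ofer and H\"ubner-Rosenau
(arXiv:2604.14792) use in randomly perforated domains.
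\end{abstract}

\section{Introduction}

Oars, sails and wings work because they have sharp edges. The theory of ideal
fluids does not explain this. It predicts that a body set into uniform motion
creates no vorticity and feels no drag, which is d'Alembert's paradox, and it
leaves the circulation around a wing undetermined. The accepted explanation is
that an arbitrarily small viscosity has an effect of order one at an edge. There
are three classical predictions:
\begin{enumerate}
\item \emph{vortex shedding:} the flow separates at the edge
(Helmholtz \cite{Hel}) and forms a starting vortex of size $t^{2/3}$ and
circulation $t^{1/3}$ (Kaden \cite{Kad}, see also \cite{Pul});
\item \emph{drag:} the vortex causes a force of order $t^{-1/3}$ that does not
depend on the viscosity \cite{Gra};
\item \emph{Kutta condition:} the ideal flow that is selected does not have the
inverse square root singularity at the edge \cite{Kut}.
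\end{enumerate}
They are supported by experiments, simulations and formal asymptotics, see the
survey \cite{Cri}. To our knowledge, none of them has been deduced rigorously
from the Navier--Stokes equations.

The underlying mathematical question is whether no-slip Navier--Stokes flows
converge in $L^2$ to the Euler flow with the same datum. In smooth domains, Kato
\cite{Kat} showed that this holds if and only if the dissipation in a boundary
layer of width $\nu$ tends to zero. Convergence is known for analytic data
\cite{SC} and for vorticity supported away from the boundary \cite{Mae}. In the
other direction, the instabilities in \cite{GN} are of order one in $L^\infty$
but not in $L^2$, and the anomalous dissipation in \cite{BD} is driven by a force
that depends on $\nu$. Vasseur and Yang \cite{VY} bound the limiting distance to a
regular Euler flow from above. We know of no positive lower bound for a fixed
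obstacle and a fixed datum without a force. Outside thin or singular planar
obstacles, Euler flows have been constructed in \cite{Lac,GL} as limits of Euler
flows in smooth domains.

More is known when the obstacles shrink with the viscosity. They are then either
invisible \cite{LM} or leave a friction force in the limit. This was shown by
H\"ofer \cite{Hof} for periodic holes and by H\"ofer and H\"ubner-Rosenau
\cite{HH} for random ones, see also \cite{HH2}. In this article we consider
a single obstacle of fixed size. We prove that
vorticity is shed at least at the predicted rate, that the mean drag has the
predicted order, and that strong limits satisfy the Kutta condition. In
particular, the answer to the question above is negative for obstacles with a
sharp edge.

\subsection{Setting and Notation}

Let $d\in\{2,3\}$ and let $\T\subset\R^d$ be compact and connected, with connected
complement $\Omega$. The edge $E\subset\partial\T$ is a nonempty finite union of
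points ($d=2$) or of disjoint smooth closed curves ($d=3$), with the counting or
length measure $\mathrm d\sigma$. Near each point of $\partial\T\setminus E$, we
assume that $\T$ is a smooth hypersurface or the closed region on one side of such
a hypersurface. Near $E$, we assume that
\begin{equation}\label{eq:edge}
\T=\{\sigma+y_1n_1(\sigma)+y_2n_2(\sigma):\ \sigma\in E,\ y_1\le0,\
g_-(\sigma,y_1)\le y_2\le g_+(\sigma,y_1)\}.
\end{equation}
Here $n_1,n_2$ is a smooth orthonormal frame normal to $E$, positively oriented if
$d=2$, and $g_-\le g_+$ are smooth with $g_\pm=\partial_{y_1}g_\pm=0$ at $y_1=0$.
The case $g_-=g_+$ describes flat or curved plates.

We write
\[
r=\dist(\cdot,E),\qquad \delta=\dist(\cdot,\T)\le r,\qquad
\Omega_R=\Omega\cap\{r<R\},
\]
and fix an open ball $B\supset\{\delta\le1\}$. The norm and scalar product of
$L^2(\Omega)$ are $\norm{\cdot}$ and $(\cdot,\cdot)$. For $d=2$ we set
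$\curl\psi=(\partial_2\psi,-\partial_1\psi)$ and
$\curl u=\partial_1u_2-\partial_2u_1$. Let $\vartheta$ be the polar angle of
$y=(y_1,y_2)$, chosen to be continuous in $\Omega$ near $E$ and zero on the
positive $y_1$-axis. The basic flow around the edge is
\begin{equation}\label{eq:S}
S=r^{-1/2}\big(\sin(\vartheta/2)\,n_1-\cos(\vartheta/2)\,n_2\big).
\end{equation}
For $d=2$ this is $\curl(2\re\sqrt{y_1+iy_2})$.

For a given velocity $V\in\R^d$ at infinity, we study
\begin{equation}\label{eq:NS}
\begin{aligned}
\partial_tu_\nu+(u_\nu\cdot\nabla)u_\nu-\nu\Delta u_\nu+\nabla p_\nu&=0,\qquad
\divg u_\nu=0\quad\text{in }\Omega,\\
u_\nu|_{\partial\Omega}=0,\qquad u_\nu|_{t=0}&=u_0,\qquad
u_\nu\to V\quad\text{at infinity}.
\end{aligned}
\end{equation}
Let $C^\infty_{c,\sigma}$ be the space of smooth divergence-free fields with
compact support in $\Omega$, and let $L^2_\sigma$ and $H^1_{0,\sigma}$ be its
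closures in $L^2$ and $H^1$. Fix a smooth divergence-free field $b_0$ that
vanishes near $\T$ and equals $V$ outside $B$, with $b_0=0$ if $V=0$. Put
\[
\N_t(\varphi)=\int_0^t\!\!\int_\Omega
[(u_\nu\cdot\nabla)\varphi]\cdot(u_\nu-V)-\nu\nabla u_\nu:\nabla\varphi\dd x\dd s,
\qquad D_\nu(t)=\nu\int_0^t\norm{\nabla u_\nu}^2\dd s .
\]
If $\varphi$ has compact support, the first term may be replaced by
$u_\nu\otimes u_\nu:\nabla\varphi$. A \emph{Leray solution} is a field with
$u_\nu-b_0\in C_w([0,\infty);L^2_\sigma)\cap
L^2_{\rm loc}([0,\infty);H^1_{0,\sigma})$ such that, for all $t\ge0$,
\begin{align}
(u_\nu(t)-u_0,\varphi)&=\N_t(\varphi)\qquad
\text{for all }\varphi\in H^1_{0,\sigma},\label{eq:weak}\\
\tfrac12\norm{u_\nu(t)-V}^2+D_\nu(t)&\le\tfrac12\norm{u_0-V}^2+W_\nu(t),
\label{eq:energy}
\end{align}
where
\begin{equation}\label{eq:W}
W_\nu(t)=(u_\nu(t)-u_0,b-V)-\N_t(b),\qquad b\in b_0+H^1_{0,\sigma}.
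\end{equation}
By \eqref{eq:weak}, $W_\nu$ does not depend on $b$. It is the \emph{work done
against the drag}: for a classical solution, an integration by parts gives
$W_\nu(t)=\int_0^tF\cdot V\dd s$, where $F$ is the force of the fluid on $\T$.
Leray solutions exist for every $u_0\in b_0+L^2_\sigma$ by the usual construction
for $u_\nu-b_0$, which needs no regularity of $\partial\Omega$. See
\cite[Chapter V]{Soh} for $V=0$; the additional terms for $V\neq0$ are a
skew-symmetric transport term and lower order terms supported in $\overline B$.

We call a smooth divergence-free field $u_0$ on $\Omega$ \emph{admissible} if
$u_0-V\in H^1\cap W^{1,\infty}$ outside $B$, and $u_0=\curl A$ in $\Omega\cap B$
for a smooth $A$ with
\begin{equation}\label{eq:adm}
|A|\le C\delta r^{-1/2},\qquad|\nabla A|\le Cr^{-1/2},\qquad
|\nabla^2A|\le Cr^{-3/2}.
\end{equation}
It has the \emph{edge coefficient} $k\in C(E)$ if $r^{1/2}|u_0-k(\sigma)S|\to0$
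uniformly as $r\to0$. A \emph{potential flow} is an admissible field that is a
gradient. It is a stationary solution of the Euler equations, and it is the datum
created by an impulsive start of the body. We check in Lemma \ref{lem:potential}
that the following theorem applies to the potential flow past every planar
obstacle as above, for all $V$ outside one line. It also applies to the potential
flow past a disc in $\R^3$, for all $V$ not parallel to the disc.

\begin{thm}\label{thm:main}
Let $u_0$ be admissible with edge coefficient $k\not\equiv0$, and set
\[
m=m(t,\nu)=t^{2/3}+\sqrt{\nu t}\,|\log t|.
\]
There are $t_0,c,C>0$, depending only on $\T$ and $u_0$, such that the following
holds for all $0<t\le t_0$, all $0<\nu\le1$ and all Leray solutions $u_\nu$.
\begin{enumerate}[label=(\roman*)]
\item We have $c\,m\le\norm{u_\nu(t)-u_0}^2\le C\,m$.
\item If $u_0$ is a potential flow, then $c\,m\le W_\nu(t)\le C\,m$.
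\item If $\bar v$ is a weak $L^2$ limit of $u_\nu(t)-u_0$ along a sequence
$\nu\to0$, then, with $R=Ct^{2/3}$,
\[
\norm{\bar v}_{L^2(\Omega_R)}^2\ge c\,t^{2/3},\qquad
|\curl\bar v|(\Omega_R)\ge c\,t^{1/3}.
\]
\end{enumerate}
\end{thm}

\noindent Here
$|\curl\bar v|(\Omega_R)=\sup\{(\bar v,\curl\Psi):\Psi\in C^1_c(\Omega_R),\
|\Psi|\le1\}\in[0,\infty]$. This is the total variation in the open fluid region,
so vorticity that stays on the wall does not contribute to it.

For the Kutta condition, let $H^1_\T(B)$ be the closure in $H^1(B)$ of the smooth
fields that vanish near $\T$.

\begin{thm}\label{thm:kutta}
Let $\nu_j\to0$, and let $u_j\in L^2(0,T;H^1_\T(B))$ be distributional solutions
of the Navier--Stokes equations with viscosity $\nu_j$ in
$(0,T)\times(\Omega\cap B)$. Assume that
\[
\sup_j\nu_j\norm{\nabla u_j}^2_{L^2((0,T)\times B)}<\infty,\qquad
u_j\to u\quad\text{in }L^2((0,T)\times B).
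\]
If $k\in L^2((0,T)\times E)$ satisfies
\begin{equation}\label{eq:coefficient}
\lim_{R\to0}\frac1R\int_0^T\norm{u-kS}_{L^2(\Omega_R)}^2\dd t=0,
\end{equation}
then $k=0$.
\end{thm}

\noindent The bound on the dissipation holds for Leray solutions with a fixed
datum. Stationary solutions are also allowed. For them, the bound follows from the
convergence in $L^2(B)$ and the energy inequality
$\nu\norm{\nabla u}^2\le\int(\nu\nabla u-u\otimes u):\nabla b_0$. Thus, among the
irrotational flows past a planar cusped profile, only the one with the circulation
\eqref{eq:KJ} of Kutta and Joukowski can be such a limit.

The last result shows that the failure of the inviscid limit is not caused by a
singular or incompatible datum. For $d=2$ and $V=0$, an \emph{Euler flow with
bounded vorticity} is a field $u\in C_w([0,T];L^2_\sigma)$ with
$\curl u\in L^\infty((0,T)\times\Omega)$ that satisfies \eqref{eq:weak} with
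$\nu=0$ for all $\varphi\in C^\infty_{c,\sigma}$.

\begin{thm}\label{thm:smooth}
Let $d=2$ and $V=0$. There is an open and dense set of data
$u_0\in C^\infty_{c,\sigma}$ with the following property. There are no $T>0$ and
no sequence $\nu\to0$ along which Leray solutions converge weakly in
$L^2((0,T)\times\Omega)$ to an Euler flow with bounded vorticity and datum $u_0$.
\end{thm}

\noindent The form \eqref{eq:edge} of the edge is essential for the proofs. We make
no claim for smooth obstacles, for corners of positive angle, or for cusps of
unbounded curvature. We also do not identify the limit of $u_\nu$, nor decide
whether $D_\nu(t)$ tends to zero.

\subsection{Informal derivation}

Consider a flat plate in the plane, with $u_0\approx kS$ near its end. A fluid
particle at distance $r$ needs a time of order $r^{3/2}$ to turn around the edge.
At time $t$, inertia can therefore have rearranged the flow in a region of size
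$\ell=t^{2/3}$. This region carries an energy of order $\ell$ and a circulation of
order $\ell^{1/2}$. Further away, the fluid is slowed down in a diffusive layer of
width $\sqrt{\nu t}$, whose energy is of order
$\sqrt{\nu t}\int_\ell^1r^{-1}\dd r$. These are the two terms in $m$.

It remains to see why the flow has to be rearranged. The Bernoulli pressure of
$kS$ is $-k^2/(2r)$. The momentum that flows into a small disc around the edge per
unit time is then $\pi k^2n_1$, whatever the radius. This is the classical
\emph{edge suction}, see \cite{Saf}, and it is parallel to the plate. A rounded
nose can absorb it through the pressure. A flat plate can absorb it only through
friction, and friction dissipates energy. So either the fluid keeps this momentum
or it loses energy, and in both cases it moves away from $u_0$. The loss of
suction at a sharp edge is a familiar modelling principle in aerodynamics
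\cite{Pol}.

\subsection{Elements of the proof}

We compare $u_\nu$ with a field $\check u$ that satisfies the no-slip condition,
using the relative energy inequality. In \cite{Hof,HH}, the correctors that define
such a field are cut off at a length on which the local Reynolds number is small.
A Hardy inequality then absorbs the convective term into the dissipation. The step
taken in \cite{HH} is to give each hole its own length $\eta_i$, adapted to the
local geometry, and to sum the resulting errors. In this way the worst holes do
not dictate the length for all the others.

Here the role of the holes is played by the pieces of $\partial\Omega$ at dyadic
distances $r_i$ from the edge, on which the speed is at most of order
$r_i^{-1/2}$. We choose
\[
\eta_i\sim\min\{\nu r_i^{1/2},\sqrt{\nu t}\}
\]
and remove the pieces with $r_i$ below a radius $R$. A uniform length would lose a
logarithm. The local choice gives the sharp upper bound in Theorem \ref{thm:main}.
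By enlarging $R$, it also shows that the dissipation is much smaller than $m$
whenever $\norm{u_\nu(t)-u_0}^2$ is.

For the lower bound, we test \eqref{eq:NS} with a second truncated field, which
near $E$ is a translation in the direction $n_1$. By \eqref{eq:edge}, this field
can be made tangent to both faces of $\T$ while its gradient stays bounded. It
detects the edge suction, up to errors that are controlled by the dissipation.

Cutting off a vector potential in a layer of width $\nu$, together with Hardy's
inequality, goes back to Kato \cite{Kat}. On a single piece, our upper bound is of
the same order as the one in \cite{VY}. The relation between the drag and the
energy of the rotational part of the flow is discussed in \cite{Eyi}.

Section \ref{sec:corr} constructs the two fields. Section \ref{sec:edge} computes
the suction and treats the examples, and Section \ref{sec:proof} proves the
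theorems.

\section{Corrector estimates}\label{sec:corr}

We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on $\T$ and $u_0$, and
$X\sim Y$ if $X\lesssim Y\lesssim X$. Fix $r_0\le1/4$ such that in $\{r<4r_0\}$
the coordinates $(\sigma,y)$ are smooth and bi-Lipschitz, $r=|y|$,
\eqref{eq:edge} holds and $|g_\pm|\le|y_1|/2$. In $\Omega_{4r_0}$, let
\[
h=\begin{cases}
y_2&\text{if }y_1\ge0,\\
y_2-g_+(\sigma,y_1)&\text{if }y_1<0,\ y_2>g_+,\\
y_2-g_-(\sigma,y_1)&\text{if }y_1<0,\ y_2<g_-.
\end{cases}
\]
Since $g_\pm$ vanish to second order at $y_1=0$, the function $h$ has bounded first
and second weak derivatives in $\Omega_{r_0}$. In this set,
\begin{equation}\label{eq:dist}
\delta\sim|h|\quad\text{for }y_1\le0,\qquad
\delta\sim r\ge|h|\quad\text{for }y_1\ge0 .
\end{equation}

\begin{lemma}\label{lem:geometry}
For $s>0$ and $0<a\le1$,
\begin{equation}\label{eq:volume}
|\Omega\cap\{r\le s,\ \delta\le a\}|\lesssim sa .
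\end{equation}
Moreover, there is $R_0\in(0,r_0]$ such that
\begin{equation}\label{eq:hardy}
\int_{\Omega\cap\{\delta\le R_0\}}\frac{|u|^2}{\delta^2}\dd x
\lesssim\norm{\nabla u}_{L^2(B)}^2\qquad\text{for all }u\in H^1_\T(B).
\end{equation}
\end{lemma}

\begin{proof}
The set $\partial\T\cap\{r\ge r_0/2\}$ is covered by finitely many smooth graphs,
near which both estimates are standard. It remains to consider $\Omega_{r_0}$,
where \eqref{eq:volume} follows from \eqref{eq:dist}.

For \eqref{eq:hardy} we may assume that $u$ is smooth and vanishes near $\T$. In
$\{y_1\le0\}$, apply the inequality
$\int_0^a|f(s)|^2s^{-2}\dd s\le4\int_0^a|f'|^2\dd s$, valid if $f(0)=0$, on the
segments in the $y_2$-direction that start on $\T$. For $\{y_1\ge0\}$, note that
$u$ vanishes at some point of each circle $\{\sigma\text{ fixed},\ |y|=r\}$. Hence
$\int r^{-2}|u|^2\lesssim\int|\nabla u|^2$ on each such circle. Integrate over the
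remaining variables and use \eqref{eq:dist}.
\end{proof}

Let $\chi:\R\to[0,1]$ be smooth with $\chi=0$ on $(-\infty,1/2]$ and $\chi=1$ on
$[1,\infty)$, and let $\zeta=1-\chi$. Let $\tilde\delta$ and $\tilde r$ be the
regularized distances to $\T$ and $E$ from \cite[Chapter VI, Theorem 2]{Ste}. They
are smooth in $\Omega$, and after multiplication by constants they satisfy
\[
\delta\le\tilde\delta\lesssim\delta,\qquad r\lesssim\tilde r\le r,\qquad
|\nabla^j\tilde\delta|\lesssim\delta^{1-j},\qquad
|\nabla^j\tilde r|\lesssim r^{1-j}\qquad(j=1,2).
\]
Given an admissible $u_0$ and parameters $0<\eps\le R\le R_0$ and
$0<\lambda\le1$, we define
\begin{equation}\label{eq:corrector}
\frac1\eta=\frac1{\lambda\nu\tilde r^{1/2}}+\frac1\eps,\qquad
u^R=\curl\big(\chi(r/R)A\big),\qquad
\check u=\curl\big(\chi(\tilde\delta/\eta)\chi(r/R)A\big)
\end{equation}
in $\Omega\cap B$. Both fields equal $u_0$ where $\delta>R$, and we extend them by
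$u_0$ outside $B$.

\begin{lemma}\label{lem:corrector}
We have $\check u\in b_0+H^1_{0,\sigma}$, and the following estimates hold.
\begin{enumerate}[label=(\roman*)]
\item $\norm{u^R-u_0}^2\lesssim R$ and $\norm{\check u-u^R}^2\lesssim\eps|\log R|$.
\item $\nu\norm{\nabla\check u}^2\lesssim\lambda^{-1}R^{-1/2}+\nu\eps^{-1}|\log R|$.
\item For all $u\in b_0+H^1_{0,\sigma}$,
\[
\int_\Omega|u|\,|\nabla\check u|\,|u-\check u|\dd x
\lesssim\lambda\nu\norm{\nabla u}^2+R^{-3/2}\norm{u-u_0}^2+R^{-1/2}.
\]
\end{enumerate}
\end{lemma}

\noindent Letting $\eps=R\to0$ in (i) shows that admissible fields belong to
$b_0+L^2_\sigma$.

\begin{proof}
The field $\check u-b_0$ is divergence-free, lies in $H^1(\R^d)$ and vanishes near
$\T$. Cutting it off on large annuli and correcting the divergence there with
Bogovskii's operator shows that it lies in $H^1_{0,\sigma}$.

\textit{Step 1: Pointwise bounds.} Since $\delta\le r$, the potential
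$\chi(r/R)A$ satisfies \eqref{eq:adm} uniformly in $R$. The fields $\check u$ and
$u^R$ vanish for $r<R/2$, and they agree outside the layer
\[
L=\Omega\cap\{\tilde\delta\le\eta,\ r\ge R/2\}.
\]
We have $|\nabla^j(1/\eta)|\lesssim\eta^{-1}r^{-j}$. Where
$\eta/2\le\tilde\delta\le\eta$, we have $\eta\sim\delta\le r$. Therefore
$|\nabla^j\chi(\tilde\delta/\eta)|\lesssim\eta^{-j}$ for $j=1,2$. Using
$\delta\le\eta\le2r$ in $L$, we find in $\Omega\cap B$
\begin{equation}\label{eq:pointwise}
|\check u|+|u^R|\lesssim r^{-1/2},\qquad
|\nabla\check u|\lesssim r^{-3/2}\mathbf 1_{\{r\ge R/2\}}
+r^{-1/2}\eta^{-1}\mathbf 1_L .
\end{equation}
For $i\ge0$, set
\[
r_i=2^{i-1}R,\qquad L_i=L\cap\{r_i\le r<2r_i\},\qquad
\eta_i=\min\{\lambda\nu r_i^{1/2},\eps\}.
\]
At most $C|\log R|$ of the pieces $L_i$ are nonempty, and the sums below run over
these. On $L_i$ we have $\eta\sim\eta_i$, so \eqref{eq:volume} gives
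$|L_i|\lesssim r_i\eta_i$.

\textit{Step 2: Proof of (i) and (ii).} By \eqref{eq:pointwise},
\[
\norm{u^R-u_0}^2\lesssim\int_{\Omega_R}r^{-1}\dd x\lesssim R,\qquad
\norm{\check u-u^R}^2\lesssim\sum_i\eta_i\lesssim\eps|\log R| .
\]
In the same way, using $\eps\le R$,
\[
\nu\norm{\nabla\check u}^2\lesssim\frac\nu R+\sum_i\frac\nu{\eta_i}
\lesssim\frac1\lambda\sum_ir_i^{-1/2}+\frac\nu\eps|\log R| .
\]
The remaining sum is geometric and of order $R^{-1/2}$.

\textit{Step 3: Proof of (iii).} In $L$, the integrand is at most
$2|\nabla\check u|(|u|^2+|\check u|^2)$. Since
$\delta\le\eta\le\lambda\nu r^{1/2}$ there, \eqref{eq:hardy} yields
\[
\int_L|\nabla\check u|\,|u|^2\dd x
\lesssim\int_Lr^{-1/2}\eta\,\frac{|u|^2}{\delta^2}\dd x
\lesssim\lambda\nu\norm{\nabla u}^2 .
\]
Furthermore,
$\int_L|\nabla\check u||\check u|^2\lesssim
\sum_ir_i^{-3/2}\eta_i^{-1}|L_i|\lesssim R^{-1/2}$.

Write $v=u-u_0$. In $(\Omega\cap B)\setminus L$ we have
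$|u|+|u-\check u|\lesssim|v|+r^{-1/2}$. This region therefore contributes at most
\[
C\int_{\Omega\cap B\cap\{r\ge R/2\}}r^{-3/2}(|v|^2+r^{-1})\dd x
\lesssim R^{-3/2}\norm v^2+R^{-1/2}.
\]
Outside $B$, the integrand is at most $(|u_0|+|v|)|\nabla u_0||v|$, and its
integral is at most $C(1+\norm v^2)$.
\end{proof}

We turn to the second field. Let $\tau=n_1\times n_2$ if $d=3$, and $\tau=1$ if
$d=2$. For constants $0<\eta\le R\le R_0$, define in $\Omega$
\[
H_R=\zeta(r/R)\,h\,\tau,\qquad\Phi_R=\curl H_R,\qquad
\Phi_{R,\eta}=\curl\big(\chi(\tilde\delta/\eta)H_R\big).
\]
They vanish for $r\ge R$. By \eqref{eq:dist} and the bounds on $h$,
\begin{equation}\label{eq:H}
|H_R|\lesssim\delta,\qquad|\nabla H_R|\lesssim1,\qquad
|\nabla^2H_R|\lesssim R^{-1}.
\end{equation}

\begin{lemma}\label{lem:test}
The field $\Phi_{R,\eta}$ is Lipschitz and divergence-free, with compact support
in $\Omega\cap B$. It satisfies
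\[
\norm{\Phi_{R,\eta}}\lesssim R,\qquad
\norm{\Phi_{R,\eta}-\Phi_R}^2\lesssim R\eta,\qquad
\norm{\nabla\Phi_{R,\eta}}^2\lesssim R/\eta,
\]
and, for all $u\in H^1_\T(B)$,
\[
\int_\Omega|u|^2\,|\nabla(\Phi_{R,\eta}-\Phi_R)|\dd x
\lesssim\eta\norm{\nabla u}_{L^2(B)}^2 .
\]
\end{lemma}

\begin{proof}
The difference $\Phi_{R,\eta}-\Phi_R$ vanishes outside
$\Omega_R\cap\{\delta\le\eta\}$, a set of measure at most $CR\eta$. By
\eqref{eq:H}, it is bounded by $C$ and its gradient by $C/\eta$. Together with
$|\Omega_R|\lesssim R^2$, this gives the three norm bounds. For the last estimate,
use $1/\eta\le\eta/\delta^2$ on this set and apply \eqref{eq:hardy}.
\end{proof}

\section{Some results on the edge singularity}\label{sec:edge}

\subsection{Computing the suction}

\begin{lemma}\label{lem:suction}
Let $R\le R_0$, $u\in L^2(\Omega_R)$ and $k\in L^2(E)$, and put
$e=R^{-1/2}\norm{u-kS}_{L^2(\Omega_R)}$. Then
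\[
\Big|\int_\Omega u\otimes u:\nabla\Phi_R\dd x-\pi\norm k_{L^2(E)}^2\Big|
\lesssim R\norm k_{L^2(E)}^2+e\norm k_{L^2(E)}+e^2 .
\]
\end{lemma}

\begin{proof}
\textit{Step 1: The flat edge.} In the $y$-plane, let
$\Phi=\curl(\zeta(|y|)y_2)$. This field equals $(1,0)$ for $|y|\le1/2$. By
\eqref{eq:S},
\[
M:=S\otimes S-\tfrac12|S|^2\,\mathrm{Id}
=\frac1{2|y|}\begin{pmatrix}-\cos\vartheta&-\sin\vartheta\\
-\sin\vartheta&\cos\vartheta\end{pmatrix}.
\]
This matrix is smooth in $\R^2\setminus\{0\}$. It is divergence-free there,
because $S$ is locally free of divergence and curl. Moreover, $My=(-1/2,0)$. Since
$\divg\Phi=0$, an integration by parts in $\{|y|>1/2\}$ gives
\begin{equation}\label{eq:pi}
\int_{\R^2}S\otimes S:\nabla\Phi\dd y=\int_{|y|>1/2}M:\nabla\Phi\dd y
=-\int_{|y|=1/2}\frac{My}{|y|}\cdot(1,0)\dd\mathcal H^1=\pi .
\end{equation}

\textit{Step 2: The general case.} We have $|\nabla\Phi_R|\lesssim R^{-1}$ and
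$\norm{kS}^2_{L^2(\Omega_R)}\lesssim R\norm k_{L^2(E)}^2$. Replacing $u$ by $kS$
therefore costs at most $C(e\norm k_{L^2(E)}+e^2)$.

In $\Omega_R$ we have $|\nabla^j(h-y_2)|\lesssim R^{2-j}$ for $j=0,1,2$ and
$\nabla y_l=n_l+O(r)$. The derivatives of the frame and of the coordinates are
bounded. Hence, in the frame $n_1,n_2$,
\[
\nabla\Phi_R=R^{-1}(\nabla\Phi)(y/R)+O(1).
\]
Also $\mathrm dx=(1+O(r))\dd\sigma\dd y$, and $\T$ meets each circle $|y|=r$ in
an angle $O(r)$. Each of these three errors contributes at most
$CR\norm k^2_{L^2(E)}$. What remains is
\[
\int_Ek^2\int_{\R^2}S\otimes S:R^{-1}(\nabla\Phi)(y/R)\dd y\dd\sigma,
\]
which equals $\pi\norm k_{L^2(E)}^2$ by scaling and \eqref{eq:pi}.
\end{proof}

\subsection{Planar flows and the disc}

The facts in this subsection are classical, and we include short proofs. Let $d=2$
and identify $\R^2$ with $\mathbb C$. Near a point of $E$, we use the conformal
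coordinate $w=r^{1/2}e^{i\vartheta/2}$. It maps the two faces of $\T$ to
\[
w=\pm is\big(1-is^{-2}g_\pm(-s^2)\big)^{1/2}=\pm is+O(s^3),\qquad s\ge0 .
\]
These two smooth arcs form a single $C^{2,1}$ curve, tangent to the imaginary axis
at $0$.

\begin{lemma}\label{lem:expansion}
Let $d=2$ and let $u\in L^2_\sigma$ have bounded curl. Then there is $k:E\to\R$
with
\[
\max_E|k|+\sup_{\Omega_{r_0}}r^{1/4}|u-kS|
\lesssim\norm u+\norm{\curl u}_{L^\infty(\Omega)} .
\]
\end{lemma}

\begin{proof}
Since $\T$ is connected, $u=\curl\psi$ in $B$ for some $\psi\in H^1_\T(B)$. In the
variable $w$, the function $\psi$ has the same Dirichlet integral, a bounded
Laplacian and zero boundary values on a $C^{2,1}$ curve. By $W^{2,4}$ regularity
up to the boundary \cite[Chapter 9]{GT}, it is of class $C^{1,1/2}$, with the
corresponding bound. Thus $\nabla_w\psi=(2k,0)+O(|w|^{1/2})$ for some $k$. The
claim follows from the chain rule and $S=\curl(2\re w)$.
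\end{proof}

Let $Z:\Omega\to\{|Z|>1\}$ be the conformal map with $Z(x)=ax+O(1)$ at infinity,
where $a>0$. The function $G=\log|Z|$ is positive and harmonic, and it vanishes on
$\partial\Omega$. We apply Schauder's estimates and Hopf's lemma
\cite[Chapters 3 and 6]{GT} to it. They show that $Z$ is smooth up to each side of
$\partial\Omega\setminus E$, and that near $E$ it is $C^2$ up to the boundary as a
function of $w$, with nonzero derivative. In particular, $G$ satisfies
\eqref{eq:adm}, and $\curl G=k_GS+O(1)$ with $k_G>0$ on $E$.

\begin{lemma}\label{lem:potential}
\begin{enumerate}[label=(\roman*)]
\item Let $d=2$. Then $U=a^{-1}\curl\im(\bar VZ+V/Z)$ is a potential flow, with
edge coefficient $k(\sigma)=2a^{-1}k_G(\sigma)\im(\bar VZ(\sigma))$.
\item Let $d=3$ and $\T=\{x_1^2+x_2^2\le1,\ x_3=0\}$. Then there is a potential
flow with $|k|=\sqrt2\,|V_3|/\pi$.
\end{enumerate}
\end{lemma}

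\begin{proof}
(i) The field $U$ is the gradient of $a^{-1}\re(\bar VZ+V/Z)$, and $U-V$ and its
gradient are $O(|x|^{-2})$ at infinity. Its stream function equals
$2a^{-1}\sinh(G)\im(\bar VZ/|Z|)$. By the regularity of $Z$, this gives
\eqref{eq:adm} and the formula for $k$.

(ii) Let $s=(x_1^2+x_2^2)^{1/2}$, and let $G(z)=\log|z+\sqrt{z^2-1}|$ be the above
function for the segment $[-1,1]$. Then $\xi=\sinh G(s+ix_3)$ is the oblate
spheroidal coordinate. The irrotational flow past the disc \cite[\S108]{Lam} is
$\curl A$, where
\[
A=\frac{V_3}\pi\Big(\arctan\xi+\frac\xi{1+\xi^2}\Big)(-x_2,x_1,0)
+x_3(V_2,-V_1,0).
\]
It is a gradient because $\Omega$ is simply connected. The bracket is a smooth
function of $\xi$. It equals $2\xi+O(\xi^3)$ near zero and $\pi/2+O(\xi^{-3})$
near infinity. Since $G$ is even in $s$ and satisfies \eqref{eq:adm} in the plane,
$\curl A$ is admissible. Finally, $G(1+y)=\sqrt2\re\sqrt y+O(|y|^{3/2})$, and this
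expansion can be differentiated. This gives the value of $|k|$.
\end{proof}

The planar irrotational flow with circulation $\Gamma$ is
$U-\frac\Gamma{2\pi}\curl G$. By (i), its singular part at $\sigma\in E$ vanishes
if and only if
\begin{equation}\label{eq:KJ}
\Gamma=4\pi a^{-1}\im(\bar VZ(\sigma)).
\end{equation}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:kutta} and
\ref{thm:smooth}}\label{sec:proof}

Theorem \ref{thm:main} follows from an upper and a lower bound for the
dissipation. We state them first and prove them at the end of the section.

\begin{defi}
Fix $\lambda\le1$ so small that $\lambda$ times the constant in Lemma
\ref{lem:corrector}(iii) is at most $1/4$. For $\Lambda\ge1$, $\nu\le1$ and
$0<t\le(R_0/\Lambda)^2$, let $\check u_\Lambda$ be the field $\check u$ from
\eqref{eq:corrector} with
\[
R=\Lambda\max\{t^{2/3},\sqrt{\nu t}\},\qquad\eps=\Lambda\sqrt{\nu t}.
\]
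We write $v=u_\nu-u_0$.
\end{defi}

\noindent We have $t\le R\le R_0$ and $R\le\Lambda m$. Hence Lemma
\ref{lem:corrector}(i) gives
\begin{equation}\label{eq:close}
\norm{\check u_\Lambda-u_0}^2\lesssim\Lambda m .
\end{equation}

\begin{prop}\label{prop:upper}
Let $u_0$ be admissible and $t\le(R_0/\Lambda)^2$. Then, with constants that do
not depend on $\Lambda$,
\begin{align}
\sup_{s\le t}\norm{v(s)}^2+D_\nu(t)+|\N_t(\check u_1)|&\lesssim m,
\label{eq:upper}\\
D_\nu(t)-2(v(t),\check u_\Lambda-u_0)&\lesssim\Lambda^{-1/2}m .
\label{eq:dissipation}
\end{align}
\end{prop}

\begin{prop}\label{prop:lower}
In the setting of Theorem \ref{thm:main}, there are $K\ge1$ and $t_1>0$, depending
only on $\T$ and $u_0$, such that for $t\le t_1$ and $\nu\le1$
\begin{equation}\label{eq:lower}
m\lesssim D_\nu(t)+|(v(t),\Theta)|,\qquad
\Theta=\begin{cases}
t^{-1/3}\,\Phi_{Kt^{2/3},\,\nu t^{1/3}}&\text{if }\sqrt{\nu t}\,|\log t|\le t^{2/3},\\
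0&\text{otherwise.}
\end{cases}
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Insert \eqref{eq:dissipation} into \eqref{eq:lower}, and fix $\Lambda$ so large
that the term $\Lambda^{-1/2}m$ can be absorbed on the left. For
$t\le t_0:=\min\{t_1,(R_0/\Lambda)^2\}$, we obtain
\begin{equation}\label{eq:twotests}
m\lesssim|(v(t),\check u_\Lambda-u_0)|+|(v(t),\Theta)| .
\end{equation}
By \eqref{eq:close} and Lemma \ref{lem:test}, both test fields have norm at most
$Cm^{1/2}$. Hence $m\lesssim\norm{v(t)}^2$. Together with \eqref{eq:upper}, this
proves (i).

If $u_0$ is a potential flow, then $u_0-V$ is a square integrable gradient. It is
therefore orthogonal to $v(t)\in L^2_\sigma$. Thus \eqref{eq:energy} and
\eqref{eq:W} become
\[
\tfrac12\norm{v(t)}^2+D_\nu(t)\le W_\nu(t)
=(v(t),\check u_1-u_0)-\N_t(\check u_1).
\]
Now (ii) follows from (i), \eqref{eq:close} and \eqref{eq:upper}.

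For (iii), fix $t$ and set
\[
\Psi_1=-\zeta\big(r/(\Lambda t^{2/3})\big)A,\qquad\Psi_2=t^{-1/3}H_{Kt^{2/3}} .
\]
As $\nu\to0$, Lemmas \ref{lem:corrector}(i) and \ref{lem:test} show that
$\check u_\Lambda-u_0\to\curl\Psi_1$ and $\Theta\to\curl\Psi_2$ strongly in
$L^2(\Omega)$. We may therefore pass to the weak limit in \eqref{eq:twotests}:
\[
t^{2/3}\lesssim|(\bar v,\curl\Psi_1)|+|(\bar v,\curl\Psi_2)| .
\]
Both $\Psi_l$ vanish for $r\ge\max\{\Lambda,K\}t^{2/3}$. By \eqref{eq:adm} and
\eqref{eq:H}, they satisfy $\norm{\curl\Psi_l}\lesssim t^{1/3}$ and
$|\Psi_l|\lesssim t^{1/3}$. The first bound gives the first claim. Since
$\Psi_l/\delta\in L^2(\Omega)$, the compactly supported $C^1$ fields
$\chi(\tilde\delta/\eta)\Psi_l$ converge to $\Psi_l$ in $H^1(\Omega)$ as
$\eta\to0$. Hence the second bound gives
$t^{2/3}\lesssim t^{1/3}|\curl\bar v|(\Omega_R)$ for every
$R>\max\{\Lambda,K\}t^{2/3}$.
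\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kutta}]
Let $\beta\in C_c^\infty(0,T)$ and $R\le R_0$. Put $\eta=\nu_jR^{1/3}$, which is at
most $R$ for large $j$. By mollification, we may test the equation for $u_j$ with
$\beta\,\Phi_{R,\eta}$. Let $D$ be the bound on the dissipation. Lemma
\ref{lem:test} yields
\[
\Big|\int_0^T\!\beta\int_\Omega u_j\otimes u_j:\nabla\Phi_R\dd x\dd t\Big|
\le C_\beta\Big(R\norm{u_j}_{L^2((0,T)\times B)}+\frac\eta{\nu_j}D
+\Big(\frac{\nu_jR}\eta D\Big)^{1/2}\Big).
\]
The three terms come from the time derivative, the convective term in the layer
and the viscous term. The right-hand side is $O(R^{1/3})$ uniformly in $j$. Since
$\nabla\Phi_R$ is bounded and independent of $j$, we can let $j\to\infty$, and the
same bound holds for $u$. We then let $R\to0$. By Lemma \ref{lem:suction} and
\eqref{eq:coefficient},
\[
\pi\int_0^T\beta(t)\norm{k(t)}_{L^2(E)}^2\dd t=0 .
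\]
As $\beta$ is arbitrary, $k=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
\textit{Step 1: Choice of the data.} Fix $\sigma_0\in E$ and consider the
holomorphic function
\[
Q+iP=i\,\frac{Z+Z(\sigma_0)}{Z-Z(\sigma_0)}\qquad\text{in }\Omega .
\]
Then $\nabla Q=\curl P$, and $P=0$ on $\partial\Omega\setminus E$. By the
regularity of $Z$, we have $|P|+|Q|\lesssim r^{-1/2}$ and
$|\nabla Q|\lesssim r^{-3/2}$ in $\Omega\cap B$. At infinity,
$\nabla Q=O(|x|^{-2})$. Define
\[
q(u_0)=\int_\Omega u_0\otimes u_0:\nabla^2Q\dd x,\qquad
u_0\in C^\infty_{c,\sigma}.
\]
Since $Q$ is not affine, there are a ball in $\Omega$ and a unit vector $e$ such
that $e\cdot\nabla^2Q\,e$ has a strict sign in that ball. Let $\phi\ne0$ be a test
function on the ball, and write $e^\perp=(-e_2,e_1)$. Then
\[
q\big(\curl(n^{-1}\phi\sin(ne^\perp\cdot x))\big)\to
\tfrac12\int\phi^2\,e\cdot\nabla^2Q\,e\dd x\ne0\qquad\text{as }n\to\infty .
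\]
So $q$ is a nonzero continuous quadratic form, and $\{q\ne0\}$ is open and dense.
We now assume that $u_\nu\rightharpoonup u$ along a sequence, where $u$ is an
Euler flow with bounded vorticity $\omega$, and show that $q(u_0)=0$.

\textit{Step 2: The Kutta condition.} By interior regularity, $u(t)$ is locally in
$H^1$, and $(u\cdot\nabla)u=\omega u^\perp+\frac12\nabla|u|^2$. Hence
\begin{equation}\label{eq:euler}
(u(t)-u_0,\varphi)=-\int_0^t(\omega u^\perp,\varphi)\dd s
\end{equation}
for $\varphi\in C^\infty_{c,\sigma}$, and by density for all
$\varphi\in L^2_\sigma$. Thus $u$ is Lipschitz in time with values in
$L^2_\sigma$, and $\norm{u(t)}=\norm{u_0}$. For $V=0$, inequality
\eqref{eq:energy} reads $\norm{u_\nu(t)}^2+2D_\nu(t)\le\norm{u_0}^2$. So the
dissipation is bounded, and the weak convergence is strong. By Lemma
\ref{lem:expansion}, $u$ satisfies \eqref{eq:coefficient} for some bounded $k$,
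and Theorem \ref{thm:kutta} gives $k=0$. Therefore
\begin{equation}\label{eq:regular}
|u(t)|\le Cr^{-1/4}\quad\text{in }\Omega_{r_0}
\end{equation}
for almost every $t$, and by continuity for every $t\in[0,T]$.

\textit{Step 3: Conclusion.} The field $\nabla(\chi(r/R)Q)$ is orthogonal to
$L^2_\sigma$. The field $\curl(\chi(r/R)P)$ is admissible, so it belongs to
$L^2_\sigma$. Both equal $\nabla Q$ for $r>R$, and both are bounded by $Cr^{-3/2}$
near $E$. By \eqref{eq:regular} and the integrability of $r^{-7/4}$, we may let
$R\to0$. The first field gives $\int u(t)\cdot\nabla Q=0$ for all $t$. The second,
inserted into \eqref{eq:euler}, then gives
\[
\int_0^t\!\!\int_\Omega\omega\,u^\perp\cdot\nabla Q\dd x\dd s=0
\qquad\text{for all }t\le T .
\]
As $s\to0$, we have $\omega(s)\to\curl u_0$ weakly-$*$ in $L^\infty$. By
\eqref{eq:regular}, also $u^\perp(s)\cdot\nabla Q\to u_0^\perp\cdot\nabla Q$ in
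$L^1$. Dividing by $t$, letting $t\to0$ and using $\Delta Q=0$, we arrive at
\[
0=\int_\Omega(\curl u_0)\,u_0^\perp\cdot\nabla Q\dd x
=\int_\Omega[(u_0\cdot\nabla)u_0]\cdot\nabla Q\dd x=-q(u_0).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
We keep $t$ fixed, and with it $m$, $R$, $\eps$ and $\check u_\Lambda$. Let
$0\le s\le t$.

\textit{Step 1: Relative energy inequality.} Take $b=\check u_\Lambda$ in
\eqref{eq:W}, and expand $u_\nu-V=v+(u_0-V)$ in \eqref{eq:energy}. This gives
\begin{equation}\label{eq:relative}
\tfrac12\norm{v(s)}^2+D_\nu(s)
\le(v(s),\check u_\Lambda-u_0)-\N_s(\check u_\Lambda).
\end{equation}

\textit{Step 2: Bounding $\N_s(\check u_\Lambda)$.} Extended by zero, $u_\nu$ is
divergence-free in $\R^d$. Hence
$\int[(u_\nu\cdot\nabla)\check u_\Lambda]\cdot(\check u_\Lambda-V)=0$, and
\[
\N_s(\check u_\Lambda)=\int_0^s\!\!\int_\Omega
[(u_\nu\cdot\nabla)\check u_\Lambda]\cdot(u_\nu-\check u_\Lambda)
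-\nu\nabla u_\nu:\nabla\check u_\Lambda .
\]
We apply Lemma \ref{lem:corrector}(iii) to the first term. At each time, the
second term is at most
$\frac\nu4\norm{\nabla u_\nu}^2+\nu\norm{\nabla\check u_\Lambda}^2$ in modulus,
and we use Lemma \ref{lem:corrector}(ii). By the choice of $\lambda$, $R$ and
$\eps$,
\begin{equation}\label{eq:N}
\begin{aligned}
|\N_s(\check u_\Lambda)|
&\le\tfrac12D_\nu(s)+C\Big(R^{-3/2}\int_0^s\norm v^2+tR^{-1/2}
+\frac{\nu t}\eps|\log R|\Big)\\
&\le\tfrac12D_\nu(s)+C\Lambda^{-1/2}\Big(\frac1t\int_0^s\norm v^2+m\Big).
\end{aligned}
\end{equation}

\textit{Step 3: Conclusion.} First take $\Lambda=1$. From \eqref{eq:relative},
\eqref{eq:N}, \eqref{eq:close} and Young's inequality, we get
\[
\norm{v(s)}^2+D_\nu(s)\lesssim m+\frac1t\int_0^s\norm v^2 .
\]
Gr\"onwall's lemma on $[0,t]$, followed by \eqref{eq:N}, yields \eqref{eq:upper}.
For general $\Lambda$, insert \eqref{eq:upper} into the integral in \eqref{eq:N}.
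Then \eqref{eq:relative} at $s=t$ gives \eqref{eq:dissipation}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
\textit{Step 1: The case $\sqrt{\nu t}\,|\log t|\le t^{2/3}$.} Here
$m\le2t^{2/3}$ and $\nu\le t^{1/3}$. Put $R=Kt^{2/3}$ and
$\eta=\nu t^{1/3}\le R$. By \eqref{eq:upper}, for all $s\le t$,
\[
R^{-1/2}\norm{u_\nu(s)-kS}_{L^2(\Omega_R)}
\le CK^{-1/2}+R^{-1/2}\norm{u_0-kS}_{L^2(\Omega_R)} .
\]
The last term tends to zero with $R$. We first choose $K$ large and then $t_1$
small, so that $R\le R_0$ and Lemma \ref{lem:suction} gives
\[
\int_\Omega u_\nu(s)\otimes u_\nu(s):\nabla\Phi_R\dd x\ge\norm k_{L^2(E)}^2
\qquad\text{for all }s\le t\le t_1 .
\]
Now take $\varphi=\Phi_{R,\eta}$ in \eqref{eq:weak}. By Lemma \ref{lem:test},
\begin{align*}
t\norm k_{L^2(E)}^2
&\le(v(t),\Phi_{R,\eta})+C\frac\eta\nu D_\nu(t)
+C\Big(\frac{\nu tR}\eta D_\nu(t)\Big)^{1/2}\\
&\lesssim t^{1/3}\Big(|(v(t),\Theta)|+D_\nu(t)+\big(t^{2/3}D_\nu(t)\big)^{1/2}\Big).
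\end{align*}
Dividing by $t^{1/3}$ and using Young's inequality, we obtain \eqref{eq:lower}.

\textit{Step 2: The case $\sqrt{\nu t}\,|\log t|>t^{2/3}$.} We have
$|S|=r^{-1/2}$ and $k\not\equiv0$. Hence there is $r_1\in(0,r_0]$ such that the
trace of $u_0$ on the upper face satisfies
\[
\int_E|u_0(\sigma,y_1,g_+(\sigma,y_1))|^2\dd\sigma\gtrsim|y_1|^{-1}
\qquad\text{for }-r_1<y_1<0 .
\]
For almost every $s$, the trace of $v(s)$ on this face is $-u_0$. On each segment
$g_+<y_2<g_++|y_1|$, we apply to $v(s)$ the inequality
\[
|f(0)|^2\le\frac1l\int_0^l|f|^2+2\int_0^l|f|\,|f'|,\qquad l=|y_1| .
\]
After decreasing $t_1$, we have $m\le t^{1/3}<r_1$. We integrate over $\sigma\in E$
and $m<|y_1|<r_1$. By \eqref{eq:adm}, the $L^2$ norm of $\nabla u_0$ on this
region is at most $Cm^{-1/2}$. Using \eqref{eq:upper}, we find for almost every
$s\le t$
\[
\log\frac{r_1}m\lesssim\frac{\norm{v(s)}^2}m
+\norm{v(s)}\big(\norm{\nabla u_\nu(s)}+m^{-1/2}\big)
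\lesssim1+m^{1/2}\norm{\nabla u_\nu(s)} .
\]
For small $t_1$, this implies $|\log t|\lesssim m^{1/2}\norm{\nabla u_\nu(s)}$.
Squaring and integrating in time gives
\[
D_\nu(t)\gtrsim\frac{\nu t|\log t|^2}m\ge\frac m4 .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BD} E. Bru\`e, C. De Lellis, Anomalous dissipation for the forced 3D
Navier--Stokes equations, \emph{Comm. Math. Phys.} 400 (2023).
\bibitem{Cri} D. G. Crighton, The Kutta condition in unsteady flow,
\emph{Annu. Rev. Fluid Mech.} 17 (1985).
\bibitem{Eyi} G. L. Eyink, Josephson--Anderson relation and the classical
d'Alembert paradox, \emph{Phys. Rev. X} 11 (2021).
\bibitem{GL} D. G\'erard-Varet, C. Lacave, The two-dimensional Euler equations on
singular domains, \emph{Arch. Ration. Mech. Anal.} 209 (2013).
\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic Partial Differential
Equations of Second Order}, 2nd ed., Springer, 1983.
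\bibitem{Gra} J. M. R. Graham, The lift on an aerofoil in starting flow,
\emph{J. Fluid Mech.} 133 (1983).
\bibitem{GN} E. Grenier, T. T. Nguyen, $L^\infty$ instability of Prandtl layers,
\emph{Ann. PDE} 5 (2019).
\bibitem{Hel} H. Helmholtz, \"Uber discontinuirliche Fl\"ussigkeits-Bewegungen,
\emph{Monatsber. K\"onigl. Preuss. Akad. Wiss. Berlin} (1868).
\bibitem{Hof} R. M. H\"ofer, Homogenization of the Navier--Stokes equations in
perforated domains in the inviscid limit, \emph{Nonlinearity} 36 (2023).
\bibitem{HH} R. M. H\"ofer, E. H\"ubner-Rosenau, Homogenization of the
Navier--Stokes equations in a randomly perforated domain in the inviscid limit,
arXiv:2604.14792 (2026).
\bibitem{HH2} R. M. H\"ofer, E. H\"ubner-Rosenau, From Navier--Stokes to
measure-valued Euler--Brinkman equations: homogenization in the inviscid limit,
arXiv:2611.04881 (2026).
\bibitem{Kad} H. Kaden, Aufwicklung einer unstabilen Unstetigkeitsfl\"ache,
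\emph{Ing.-Arch.} 2 (1931).
\bibitem{Kat} T. Kato, Remarks on zero viscosity limit for nonstationary
Navier--Stokes flows with boundary, in \emph{Seminar on Nonlinear Partial
Differential Equations}, Springer, 1984.
\bibitem{Kut} W. M. Kutta, Auftriebskr\"afte in str\"omenden Fl\"ussigkeiten,
\emph{Illustr. Aeronaut. Mitt.} 6 (1902).
\bibitem{Lac} C. Lacave, Two dimensional incompressible ideal flow around a thin
obstacle tending to a curve, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}
26 (2009).
\bibitem{LM} C. Lacave, A. L. Mazzucato, The vanishing viscosity limit in the
presence of a porous medium, \emph{Math. Ann.} 365 (2016).
\bibitem{Lam} H. Lamb, \emph{Hydrodynamics}, 6th ed., Cambridge University Press,
1932.
\bibitem{Mae} Y. Maekawa, On the inviscid limit problem of the vorticity equations
for viscous incompressible flows in the half-plane, \emph{Comm. Pure Appl. Math.}
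67 (2014).
\bibitem{Pol} E. C. Polhamus, \emph{A concept of the vortex lift of sharp-edge
delta wings based on a leading-edge-suction analogy}, NASA TN D-3767, 1966.
\bibitem{Pul} D. I. Pullin, The large-scale structure of unsteady self-similar
rolled-up vortex sheets, \emph{J. Fluid Mech.} 88 (1978).
\bibitem{Saf} P. G. Saffman, \emph{Vortex Dynamics}, Cambridge University Press,
1992.
\bibitem{SC} M. Sammartino, R. E. Caflisch, Zero viscosity limit for analytic
solutions of the Navier--Stokes equation on a half-space I, II,
\emph{Comm. Math. Phys.} 192 (1998).
\bibitem{Soh} H. Sohr, \emph{The Navier--Stokes Equations. An Elementary
Functional Analytic Approach}, Birkh\"auser, 2001.
\bibitem{Ste} E. M. Stein, \emph{Singular Integrals and Differentiability
Properties of Functions}, Princeton University Press, 1970.
\bibitem{VY} A. F. Vasseur, J. Yang, Boundary vorticity estimates for
Navier--Stokes and application to the inviscid limit,
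\emph{SIAM J. Math. Anal.} 55 (2023).
\end{thebibliography}

\end{document}
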